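\documentclass[10pt]{amsart}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks,citecolor=cyan,linkcolor=teal]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\PSU}{{\rm PSU}}
\newcommand{\Hff}{{\rm Hff}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\title[Universal families of Anosov subgroups]{Polygons of finite groups and universal families of Anosov subgroups of ${\rm PSL}(4,\mathbb C)$}
\author{Claude}
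\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, once hyperconvexity is dropped, a single Lie group of small dimension contains a universal family of Anosov subgroups. Every acute polygon of finite groups with an even number $p\ge6$ of sides is virtually a $2$-Anosov subgroup of $\PSL(4,\C)$, and every hyperbolic group with one-dimensional boundary embeds quasi-isometrically in such a subgroup. In particular, Anosov subgroups of $\PSL(4,\C)$ have unbounded conformal dimension, even when their limit sets have Hausdorff dimension close to $1$.
\end{abstract}

\maketitle

\section{Introduction}

A Lie group of rank one restricts its convex-cocompact subgroups $\G$ in two ways:
\begin{enumerate}[(i)]
\item \emph{Topologically}: the Gromov boundary $\partial\G$ embeds in a sphere, so its dimension is bounded.
\item \emph{Geometrically}: the embedding is quasi-symmetric, so the conformal dimension of $\partial\G$ is bounded too \cite{Pansu}.
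\end{enumerate}
The second restriction is much finer than the first. There are infinitely many hyperbolic groups with Menger curve boundary whose conformal dimensions tend to infinity \cite{Bourdon}, and a given group of rank one contains only finitely many members of such a sequence as convex-cocompact subgroups.

In higher rank the role of convex-cocompact groups is played by \emph{Anosov subgroups} (Definition \ref{d.Anosov}), due to Labourie \cite{Labourie} and Guichard--Wienhard \cite{GW}. Restriction (i) survives: Canary and Tsouvalas \cite{CT} bound the cohomological dimension of an Anosov subgroup in terms of the size of the matrices. For \emph{hyperconvex} subgroups of $\PSL(d,\C)$, Farre, Pozzetti and Viaggi \cite{FPV} recover (ii) in the strongest possible form. Such a group is virtually isomorphic to a Kleinian group. When its boundary is a circle or a Sierpinski carpet, its limit set has Hausdorff dimension less than $2$.

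This paper asks whether any trace of (ii) remains for general Anosov subgroups of a fixed Lie group. For groups with one-dimensional boundary, we show that none does, already in $\PSL(4,\C)$.

Our first result concerns \emph{polygons of finite groups}. Such an object assigns finite groups to the face, edges and vertices of a polygon, with the natural inclusions. It is \emph{acute} if the two edge groups at each vertex intersect exactly in the face group. With at least five sides, its fundamental group is hyperbolic. We write $\Hff$ for Hausdorff dimension.

\begin{thmA}\label{t.A}
Let $\G$ be the fundamental group of an acute $p$-gon of finite groups, where $p\ge6$ is even, and let $\eps>0$. A finite index subgroup of $\G$ has a faithful $2$-Anosov representation $\rho$ in $\PSU(2,2)<\PSL(4,\C)$ with
\[\Hff(\Lambda^2_\rho)<1+\eps.\]
The same subgroup embeds in $\SL(6,\Z)$ as a $1$-Anosov subgroup. If $p\ge5$ is odd, then $\G$ is virtually a $1$-Anosov subgroup of $\SL(9,\R)$.
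\end{thmA}

The target depends neither on $p$ nor on the finite groups. By Jordan's theorem on finite linear groups, this forces us to pass to finite index. We prove a more general statement, Theorem \ref{t.polygon}, which also covers all uniform lattices of Fuchsian buildings with $p$-gonal chambers.

Kapovich \cite{Kapovich} proved that acute even-sided polygons of finite groups act convex-cocompactly on some real hyperbolic space. By (ii), its dimension must grow with the groups involved. Douba, Fl\'echelles, Weisman and Zhu \cite{DFWZ} proved that every cubulated hyperbolic group is Anosov in some $\SL(d,\R)$, where $d$ again depends on the group. They point out that, by work of Kozma--Lubotzky \cite{KL} on random groups, $d$ cannot be bounded even for torsion-free groups of cohomological dimension $2$. Our second result says that this obstruction disappears when homomorphisms are replaced by quasi-isometric embeddings.

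\begin{thmA}\label{t.B}
Let $H$ be a hyperbolic group.
\begin{enumerate}
\item If $\dim\partial H\le1$, then $H$ embeds quasi-isometrically in a $2$-Anosov subgroup of $\PSL(4,\C)$.
\item If $\dim\partial H\le3$, then $H$ embeds quasi-isometrically in a $1$-Anosov subgroup of $\SL(15,\R)$.
\end{enumerate}
\end{thmA}

No linearity is assumed of $H$. Thus, in this range of dimensions, an invariant of hyperbolic groups that is monotone under quasi-isometric embeddings and bounded on the Anosov subgroups in question is bounded on all hyperbolic groups with boundary of that dimension.

Theorem \ref{t.A} applies to the standard lattice of Bourdon's building $I_{p,q}$. For $q\ge3$ its boundary is a Menger curve of conformal dimension $1+\log(q-1)/\operatorname{arccosh}\frac{p-2}2$ \cite{Bourdon}. Letting $q$ grow gives the following.

\begin{cor}
For every $\eps>0$ there is a $2$-Anosov subgroup of $\PSL(4,\C)$ whose limit set is a Menger curve of Hausdorff dimension less than $1+\eps$, and whose Gromov boundary has conformal dimension greater than $1/\eps$.
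\end{cor}

These limit sets are smaller than the bound of \cite{FPV} requires, yet the groups are arbitrarily far from Kleinian.

The same method bounds the Anosov dimension of many Coxeter groups at once. A graph is \emph{$k$-degenerate} if its vertices can be ordered so that each has at most $k$ earlier neighbors. For instance, planar graphs are $5$-degenerate.

\begin{thmA}\label{t.C}
Let $L$ be a finite $k$-degenerate graph without induced $4$-cycles. Every graph product of finite groups over $L$ is virtually a $1$-Anosov subgroup of $\SL(4(2k+1)^2,\R)$.
\end{thmA}

Our representations are products of Lorentz boosts, one family of boosts for each vertex of a graph. A panel of a building with $q$ chambers is recorded by $q$ different boost parameters in one plane, so thickness costs no dimension. The main technical result, Theorem \ref{t.gap}, is a uniform singular value gap for reduced products of boosts.

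Discrete representations of right-angled Artin groups by commuting transvections of a symmetric space go back to Wang \cite{Wang}. The use of sign conditions on a Gram matrix and of nested cones follows Danciger--Gu\'eritaud--Kassel \cite{DGK} and \cite{DFWZ}, and the contraction argument is modeled on Birkhoff's \cite{Birkhoff}. Combined with the construction in \S\ref{s.heights}, the main theorem of \cite{DFWZ} could already be used to make the dimension independent of the thickness. However, it requires a fully nondegenerate Cartan matrix, and hence one dimension for each generator. To reach dimension $6$ for all $p$ we must allow Gram matrices of very low rank, and we give a direct proof that does so.

For Theorem \ref{t.B} we lift a Lipschitz light map of David \cite{David} to the boundary of a building. The lift labels components of preimages, as in the work of Cheeger--Kleiner \cite{CK}. Related embeddings were constructed by Buyalo--Dranishnikov--Schroeder \cite{BDS} into products of trees, and by Bader--Bensaid--Petyt \cite{BBP} between Bourdon buildings.

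We do not prove Theorem \ref{t.B} for boundaries of dimension at least $4$, because our argument uses a compact right-angled hyperbolic polytope. We also leave open whether conformal dimension is bounded for Anosov subgroups of $\PSL(3,\C)$, or for Borel Anosov subgroups of a fixed group.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Products of boosts}

\subsection{Anosov representations}
We denote by $\sigma_1(A)\ge\dots\ge\sigma_d(A)$ the singular values of a matrix, and by $|\cdot|$ a word length on $\G$. We use the characterization of \cite{KLP,BPS}.

\begin{dfn}[Anosov representation]\label{d.Anosov}
A representation $\rho$ of a finitely generated group $\G$ is \emph{$k$-Anosov} if there are $c,c'>0$ such that
\[\log\frac{\sigma_k(\rho(\gamma))}{\sigma_{k+1}(\rho(\gamma))}\ge c|\gamma|-c'\qquad\text{for all }\gamma\in\G.\]
Its \emph{limit set} $\Lambda^k_\rho$ is the image of the associated boundary map in the Grassmannian of $k$-planes.
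\end{dfn}

The composition of a $k$-Anosov representation with a quasi-isometrically embedding homomorphism is $k$-Anosov, and its limit set is contained in the original one. A $1$-Anosov representation in $\SL(d,\R)$ remains $1$-Anosov after adding a trivial summand.

\subsection{Null frames}
Let $L$ be a finite simple graph with vertex set $S$. We write $s\sim t$ if $s$ and $t$ are adjacent, and $s\nsim t$ if they are \emph{distinct} and not adjacent. Throughout this section, $L$ has no induced $4$-cycle, and for every $s$ there is some $t\nsim s$.

\begin{dfn}[Null frame]
A \emph{null frame} for $L$ is a real vector space $V$ with a nondegenerate symmetric bilinear form $b$ and a spanning family $(a_s^\pm)_{s\in S}$ such that, for all signs $\epsilon,\epsilon'$,
\begin{equation}\label{e.frame}
b(a_s^\epsilon,a_s^\epsilon)=0,\qquad b(a_s^+,a_s^-)=1,\qquad
b(a_s^\epsilon,a_t^{\epsilon'})\ \begin{cases}=0&\text{if }s\sim t,\\ >0&\text{if }s\nsim t.\end{cases}
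\end{equation}
\end{dfn}

Any family satisfying \eqref{e.frame} gives a null frame after passing to its span and dividing by the radical. We use the coordinates $z_s^\pm(x)=b(x,a_s^\pm)$ and set
\[m_s(x)=\max\{|z_s^+(x)|,|z_s^-(x)|\},\qquad \|x\|=\max_s m_s(x).\]
The \emph{boost} $g_s(\tau)\in\SO_0(V,b)$ is
\[g_s(\tau)x=x+(e^\tau-1)z_s^-(x)\,a_s^++(e^{-\tau}-1)z_s^+(x)\,a_s^-.\]
It multiplies $a_s^\pm$ by $e^{\pm\tau}$ and fixes their orthogonal complement. Boosts of adjacent types commute.

Choose $M\ge1$ such that all the positive numbers in \eqref{e.frame} lie in $[1/M,M]$, and put
\[B=7M^2,\qquad C=9MB,\qquad E_0=32MBC.\]
Fix a finite set $\mathcal T\subset\R$, and numbers $E_1,E_2$ with $E_0\le E_1\le e^{|\tau|}\le E_2$ for all $\tau\in\mathcal T$.

A \emph{letter} of \emph{type} $s$ is a pair $(s,\tau)\in S\times\mathcal T$. A word is \emph{reduced} if between any two letters of the same type $s$ there is a letter of type $t\nsim s$. For $w=(s_1,\tau_1)\cdots(s_n,\tau_n)$ we write $|w|=n$ and
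\[A_w=g_{s_n}(\tau_n)\cdots g_{s_1}(\tau_1).\]
Swapping consecutive letters of adjacent types changes neither $A_w$ nor the property of being reduced. The goal of the section is the following theorem.

\begin{thm}\label{t.gap}
There are $c,c'>0$ such that every reduced word $w$ satisfies
\[\log\frac{\sigma_1(A_w)}{\sigma_2(A_w)}\ge c|w|-c'.\]
\end{thm}

All unnamed constants in this section depend only on the null frame and on $\mathcal T$.

\subsection{Invariant cones}
A \emph{state} is a clique $D\subset S$, possibly empty. For $t\notin D$ we define the new state
\[D\cdot t=\{t\}\cup\{s\in D\mid s\sim t\}.\]
A word is \emph{admissible from $D$} if, when it is read starting from $D$, the type of each letter lies outside the current state. This means that the word is reduced and that, for $s\in D$, the first letter of type $s$, if there is one, is preceded by a letter of type $t\nsim s$.

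For $\nu\in\{1,2\}$, let $K_D^\nu\subset V$ be the closed convex cone defined by the following inequalities, for all choices of signs:
\begin{enumerate}[(i)]
\item $0\le z_s^\pm\le\nu B\,z_s^\mp$ for $s\notin D$;
\item $|z_s^\pm|\le\nu C\,z_t^\epsilon$ for $s\in D$ and $t\nsim s$.
\end{enumerate}
We say that these inequalities are \emph{indexed by $s$}. In (ii) we always have $t\notin D$, since $D$ is a clique. Adding the inequalities for $y+v$ and $y-v$ shows that
\begin{equation}\label{e.order}
y\pm v\in K^\nu_D\quad\Longrightarrow\quad\|v\|\le2C\|y\|.
\end{equation}
In particular, $K^\nu_D$ contains no line.

\begin{lem}\label{l.cone}
Let $x\in K_D^\nu$, $t\notin D$ and $\tau\in\mathcal T$. Put $E=e^{|\tau|}$, $m=m_t(x)$ and $\hat x=g_t(\tau)x$.
\begin{enumerate}
\item We have $\hat x\in K^\nu_{D\cdot t}$. If $m>0$, the inequalities indexed by $t$ or by some $s\nsim t$ are strict for $\hat x$. Strict inequalities indexed by $s\sim t$ remain strict.
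\item We have $m_u(\hat x)\ge m_u(x)$ for all $u$. If $u=t$ or $u\nsim t$, then $m_u(\hat x)\ge Em/(16MB)$.
\item We have $\|\hat x-x\|\le MEm$.
\end{enumerate}
\end{lem}

\begin{proof}
By symmetry we may assume $\tau>0$. Write $B'=\nu B$, $C'=\nu C$ and $z=z_t^-(x)\in[m/B',m]$. The boost multiplies $z_t^\mp$ by $E^{\pm1}$ and does not change $z_u^\pm$ for $u\sim t$. For $u\nsim t$ it adds to $z_u^\epsilon$ the quantity
\[\delta_u^\epsilon=(E-1)z\,b(a_t^+,a_u^\epsilon)-(1-E^{-1})z_t^+(x)\,b(a_t^-,a_u^\epsilon).\]
The subtracted term lies between $0$ and $MB'z\le(E-1)z/(2M)$. Hence $(E-1)z/(2M)\le\delta_u^\epsilon\le M(E-1)z$. Since $E\ge 8MB'C'$, we obtain
\begin{equation}\label{e.delta}
\delta_u^\pm\le2M^2\delta_u^\mp,\qquad 2C'm\le\frac{Em}{4MB'}\le\delta_u^\epsilon\le MEm.
\end{equation}
We now check the inequalities for $\hat x$, one index at a time.

Let $u\nsim t$. If $u\notin D$, then (i) holds for $x$, and by \eqref{e.delta} it holds for the increment, strictly if $m>0$. So it holds for $\hat x$. If $u\in D$, then (ii) gives $|z_u^\epsilon(x)|\le C'm\le\delta_u^\epsilon/2$. Thus $z_u^\epsilon(\hat x)\in[\delta_u^\epsilon/2,3\delta_u^\epsilon/2]$, and (i) holds with the constant $6M^2<B'$. In both cases $z_u^\epsilon(\hat x)\ge\delta_u^\epsilon/2$.

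For the index $t$ and any $u\nsim t$ we have
\[m_t(\hat x)\le Em\le8MB'z_u^\epsilon(\hat x).\]
Since $8MB'<C'$, this gives (ii).

Let $s\sim t$. The coordinates $z_s^\pm$ do not change. If $s\in D$ and $u\nsim s$, then $u\ne t$, so $z_u^\pm$ does not decrease. This proves (1).

Items (2) and (3) follow from the same estimates together with $m_t(\hat x)\ge Ez\ge Em/B'$.
\end{proof}

Let $x_0=\sum_s(a_s^++a_s^-)$. Its coordinates satisfy $1\le z_s^\pm\le M^2z_s^\mp$, so $x_0$ lies in the interior of $K^1_\emptyset$. Applying Lemma \ref{l.cone} and \eqref{e.order} to $x_0\pm v$, for small $v$, gives
\begin{equation}\label{e.norm}
\|A_w\|\asymp\|A_wx_0\|\qquad\text{for reduced }w.
\end{equation}

Given a reduced word $w$, let $y_j$ be the image of $x_0$ under its first $j$ letters. We call $\mu_j=m_{s_j}(y_{j-1})\ge1$ the \emph{input} of the $j$-th letter. Put $\kappa=E_1/(16MB)\ge2$. By Lemma \ref{l.cone}(2),
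\begin{equation}\label{e.input}
m_u(y_l)\ge\kappa\mu_j\qquad\text{whenever }l\ge j\text{ and }u=s_j\text{ or }u\nsim s_j.
\end{equation}
So the inputs of the letters of a given type grow at least by the factor $\kappa$. Some type occurs at least $|w|/|S|$ times, and therefore
\begin{equation}\label{e.growth}
\|A_wx_0\|\ge\kappa^{|w|/|S|}.
\end{equation}

\subsection{Almost multiplicativity}
A word can contain long stretches that commute with a given type $s$, and along such a stretch the coordinates $z_s^\pm$ fall behind. The absence of $4$-cycles limits how many coordinates can do so.

\begin{lem}\label{l.clique}
There is $c_0>0$ such that, for every reduced $w$ and $x=A_wx_0$, the set $\{s\mid m_s(x)<c_0\|x\|\}$ is a clique.
\end{lem}

\begin{proof}
We may assume that $w$ is nonempty. Let $\mu_j$ be the largest input, let $t=s_j$, and put $N=2|S|ME_2$. The inputs of each type sum to at most twice the largest of them. By Lemma \ref{l.cone}(3) we get $\|x\|\le\|x_0\|+N\mu_j$.

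If $\mu_j\le2\|x_0\|$, then $\|x\|$ is bounded while $m_s(x)\ge1$ for all $s$. The set is then empty for small $c_0$.

Suppose that $\mu_j>2\|x_0\|$. Only letters of type $t$ or of type $t'\nsim t$ change $z_t^\pm$. Hence $\mu_j\le\|x_0\|+N\mu_l$, where $\mu_l$ is the largest input among such letters before the $j$-th. An earlier letter of type $t$ is followed, before position $j$, by a letter of type $t'\nsim t$, which has larger input by \eqref{e.input}. Therefore $s_l\nsim t$, and
\[\mu_j\ge\mu_l\ge\frac{\|x\|}{2N(N+1)}.\]
By \eqref{e.input}, every $s$ with $m_s(x)<\mu_l$ is adjacent to both $t$ and $s_l$. The common neighbors of two non-adjacent vertices form a clique, because $L$ has no induced $4$-cycle.
\end{proof}

\begin{lem}\label{l.mult}
There is $c_1>0$ such that $\|A_{w_1w_2}\|\ge c_1\|A_{w_1}\|\,\|A_{w_2}\|$ whenever $w_1w_2$ is reduced.
\end{lem}

\begin{proof}
Let $x=A_{w_1}x_0$ and $r=c_0\|x\|$, and let $\Sigma$ be the clique $\{s\mid m_s(x)<r\}$. After swapping commuting letters, write $w_2=uw_3$, where $u$ is as long as possible among words with types in $\Sigma$. Since $u$ is reduced, $|u|\le|S|$. Let $D$ be the state reached after reading $w_1u$ from $\emptyset$, and let $y=A_ux\in K_D^1$. Put
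\[\Sigma'=\{s\mid m_s(y)<r/C\},\qquad D'=D\cup\Sigma'.\]
By Lemma \ref{l.cone}(2) we have $\Sigma'\subset\Sigma$.

Let $s\in\Sigma'$ and $t\nsim s$. Then $t\notin\Sigma$, so $m_t(y)\ge r>Cm_s(y)$. By (ii) this forces $t\notin D$, and hence $D'$ is a clique. By (i) we also get $z_t^\pm(y)\ge r/B\ge m_s(y)$. It follows that $y\in K^1_{D'}$.

For every $t\notin D'$ we have $z_t^\pm(y)\ge r/(BC)$. Consequently
\[y\pm v\in K^2_{D'}\qquad\text{whenever }\|v\|\le\frac r{3BC}.\]
The word $w_3$ is admissible from $D$ because $w_1uw_3$ is reduced. It is admissible from $D'$ by the maximality of $u$. Lemma \ref{l.cone} and \eqref{e.order} now give
\[\frac r{3BC}\,\|A_{w_3}\|\le2C\|A_{w_3}y\|=2C\|A_{w_1w_2}x_0\|.\]
The lemma follows, since $r\asymp\|A_{w_1}\|$ by \eqref{e.norm} and $\|A_{w_3}\|\asymp\|A_{w_2}\|$.
\end{proof}

\subsection{Proof of Theorem \ref{t.gap}}
Put
\[\theta(w)=\frac{\sigma_2(A_w)}{\sigma_1(A_w)}=\frac{\sigma_1(\wedge^2A_w)}{\sigma_1(A_w)^2}\le1.\]
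By Lemma \ref{l.mult} there is $c_2\ge1$ such that
\begin{equation}\label{e.sub}
\theta(w_1w_2)\le c_2\,\theta(w_1)\theta(w_2)\qquad\text{if }w_1w_2\text{ is reduced}.
\end{equation}
It suffices to show that $\theta(w)\to0$ as $|w|\to\infty$. Indeed, if $c_2\theta\le1/2$ on reduced words of length $n_0$, then \eqref{e.sub} gives $\theta(w)\le2^{-\lfloor|w|/n_0\rfloor}$.

Suppose instead that arbitrarily long reduced words satisfy $\theta\ge\eta>0$. By \eqref{e.sub}, all their subwords satisfy $\theta\ge\eta/c_2^2$. The infinite reduced words whose finite subwords all satisfy this bound form a nonempty compact shift-invariant set. Choose $\omega$ in a minimal subset of it.

Let $S'$ be the set of types that occur in $\omega$. By minimality there is $R_0$ such that each subword of length $R_0$ contains every type in $S'$. Since $\omega$ is reduced, the graph $(S',\nsim)$ has no isolated vertex. It is connected, since two components would produce an induced $4$-cycle in $L$.

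For $x\in V$, let $x'\in\R^{2S'}$ be the vector of coordinates $z_s^\pm(x)$ with $s\in S'$. Boosts with types in $S'$ act on $\R^{2S'}$ by the coordinate formulas in the proof of Lemma \ref{l.cone}, compatibly with $x\mapsto x'$. Let $K_j\subset\R^{2S'}$ be the cone defined by (i) and (ii), with $\nu=1$ and all indices in $S'$, for the state reached after $j$ letters of $\omega$. Lemma \ref{l.cone} and \eqref{e.order} hold for these cones with the same proofs.

\medskip\noindent\emph{Step 1: strict invariance.}
Let $R=|S'|R_0$. We claim that the $R$ letters following position $j$ send $K_j\setminus\{0\}$ into the interior of $K_{j+R}$.

A nonzero vector has $m_s>0$ for some $s$. By Lemma \ref{l.cone}(2) this persists, and within $R_0$ letters it spreads to all $t\nsim s$. So all $m_s$ are positive after $R-R_0$ letters. Among the last $R_0$ letters, each type $s$ occurs with $m_s>0$. By Lemma \ref{l.cone}(1), the inequalities indexed by $s$ are strict from that moment on. This proves the claim.

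There are finitely many states and finitely many blocks of length $R$. By compactness there is $c_3>0$ with the following property. If $A$ is the matrix of the block following position $j$, then
\begin{equation}\label{e.Birkhoff}
Av-c_3\frac{\|v\|}{\|y\|}Ay\in K_{j+R}\qquad\text{for all }v\in K_j\text{ and }y\in\R^{2S'}\setminus\{0\}.
\end{equation}

\medskip\noindent\emph{Step 2: convergence of ratios.}
Let $A_j$ be the matrix of the first $j$ letters of $\omega$. Take $x\in K^1_\emptyset$, and put $\xi_j=A_jx$ and $y_j=A_jx_0$. Define
\[\lambda_j=\sup\{\lambda\ge0\mid\xi'_j-\lambda y'_j\in K_j\}.\]
This sequence is nondecreasing. It is bounded, because $\lambda x_0-x\in K^1_\emptyset$ for large $\lambda$ and the cones contain no line. Let $\lambda(x)$ be its limit. By \eqref{e.Birkhoff},
\[\lambda_{j+R}-\lambda_j\ge c_3\frac{\|\xi'_j-\lambda_jy'_j\|}{\|y'_j\|}.\]
Hence $\|\xi'_j-\lambda(x)y'_j\|=o(\|y_j\|)$.

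\medskip\noindent\emph{Step 3: conclusion.}
Let $v=x-\lambda(x)x_0$. The difference $A_{j+1}v-A_jv$ is a bounded linear function of $(A_jv)'$, so its norm is $o(\|y_j\|)$ by Step 2. By \eqref{e.norm}, \eqref{e.growth} and Lemma \ref{l.mult}, we have
\[\|y_j\|\le{\rm const}\cdot\kappa^{-(n-j)/|S|}\|y_n\|\qquad\text{for }j\le n.\]
Summing over $j$ gives $\|A_nv\|=o(\|A_n\|)$.

Since $K^1_\emptyset$ spans $V$, these vectors $v$ span a subspace of codimension at most one. Therefore $\sigma_2(A_n)=o(\sigma_1(A_n))$, which contradicts the choice of $\omega$.\qed

\section{Graph products of finite groups}

\subsection{Heights}\label{s.heights}
Let $(F_s)_{s\in S}$ be finite groups. Their \emph{graph product} $G$ over $L$ is the free product of the $F_s$ modulo the relations $[F_s,F_t]=1$ for $s\sim t$. We give $G$ the word length associated with $\bigcup_sF_s$.

We use Green's normal form theorem \cite{Green}. A word in nontrivial elements of the $F_s$ is geodesic if and only if it is reduced in the sense above. Two reduced words for the same element differ by swaps of letters of adjacent types.

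Let $G^0$ be the kernel of the projection $G\to\Pi=\prod_sF_s$. It has finite index in $G$.

\begin{prop}\label{p.product}
Let $V$ be a null frame for $L$. Choose functions $h_s:F_s\to\R$ such that
\[|h_s(f)-h_s(f')|\ge\log E_1\ge\log E_0\qquad\text{for }f\ne f'.\]
Then there is a faithful $1$-Anosov representation $\rho:G^0\to\SO_0(V,b)$. Its image lies in the group generated by the boosts $g_s(h_s(f)-h_s(f'))$, and $\|\rho(\gamma)x_0\|\ge\kappa^{|\gamma|/|S|}$ for all $\gamma$.
\end{prop}

\begin{proof}
Let $x\in F_s$ act on the right on $\Pi\times\SO_0(V,b)$ by
\[(f,A)\cdot x=\big(fx,\;A\,g_s(h_s(f_sx)-h_s(f_s))\big).\]
This is an action of $F_s$, because the boost parameters telescope. The actions of $F_s$ and $F_t$ commute for $s\sim t$, so we obtain an action of $G$. It commutes with left multiplication on the second factor. Hence $(1,I)\cdot\gamma=(1,\rho(\gamma))$ defines a homomorphism on $G^0$.

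Let $\mathcal T$ be the set of nonzero differences of heights. A reduced word for $\gamma$, read backwards, gives a reduced word $w$ in $S\times\mathcal T$ with $|w|=|\gamma|$ and $\rho(\gamma)=A_w$. The conclusion follows from Theorem \ref{t.gap} and \eqref{e.growth}.

For faithfulness, \eqref{e.input} shows that $A_wx_0\ne\pm x_0$ when $w$ is nonempty. Thus $\rho$ remains faithful in the projective group.
\end{proof}

\subsection{Null frames of small dimension}
In the next two lemmas $b=-\langle\cdot,\cdot\rangle$.

\begin{lem}\label{l.even}
The cycle of even length $p\ge6$ has a null frame in which $\langle\cdot,\cdot\rangle$ has signature $(4,2)$. Moreover, there are a lattice $\Z^6\subset V$ and numbers $\tau_s>0$ such that $g_s(\tau_s)\in\SL(6,\Z)$.
\end{lem}

\begin{proof}
Consider the orthogonal sum
\[V=\R^{2,1}\oplus\R n\oplus\R e_0\oplus\R e_1,\qquad\langle n,n\rangle=-1,\quad\langle e_0,e_0\rangle=\langle e_1,e_1\rangle=1.\]
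Take a convex polygon with $p/2$ vertices in the hyperboloid $\HH^2\subset\R^{2,1}$. Number its vertices and sides alternately by $\Z/p$, with even numbers for the vertices.

For even $s$, let $v_s$ be the corresponding vertex. For odd $s$, let $u_s$ be the outward unit normal of the corresponding side, choose $r_s>0$, and put
\[v_s=\cosh(r_s)\,n+\sinh(r_s)\,u_s.\]
Then $\langle v_s,v_s\rangle=-1$ for all $s$.

If $s,t$ have opposite parity, then $\langle v_s,v_t\rangle\le0$, with equality exactly when $t=s\pm1$. If $s\ne t$ have the same parity, then $\langle v_s,v_t\rangle<-1$. This is clear in the even case. In the odd case it follows from $\langle u_s,u_t\rangle<1$. Therefore the vectors
\[a_s^\pm=\frac{v_s\pm e_{s\bmod 2}}{\sqrt2}\]
satisfy \eqref{e.frame}, and they span $V$.

For the last claim, choose the polygon and the $r_s$ so that each $v_s$ is proportional to a rational vector $v_s^*$ of $\R^{2,1}\oplus\R n$. Choose a positive integer $k$ such that none of the numbers $-k\langle v_s^*,v_s^*\rangle$ is a rational square. Let $\Z^6$ be spanned by the standard basis of $\R^{2,1}$ and by $n$, $\sqrt k\,e_0$, $\sqrt k\,e_1$.

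Each plane $\R a_s^+\oplus\R a_s^-$ is then rational, indefinite and anisotropic over $\mathbb Q$. By Dirichlet's unit theorem, a nontrivial boost of this plane preserves $\Z^6$.
\end{proof}

\begin{lem}\label{l.polytope}
Let $L$ be the adjacency graph of the facets of a compact right-angled polytope in $\HH^N$. If $L$ has a proper coloring with $k$ colors, then it has a null frame of dimension at most $N+1+2k$.
\end{lem}

\begin{proof}
The graph $L$ satisfies our standing assumptions, since the reflection group of the polytope is a cocompact lattice. The outward unit normals $u_s\in\R^{N,1}$ are orthogonal for adjacent facets, and satisfy $\langle u_s,u_t\rangle<-1$ for $s\nsim t$.

For each color $i$, add an orthogonal plane with basis $f_i^\pm$, where $\langle f_i^\pm,f_i^\pm\rangle=-1$ and $\langle f_i^+,f_i^-\rangle=-2$. If $s$ has color $i$, put $a_s^\pm=u_s+f_i^\pm$. These vectors satisfy \eqref{e.frame}.
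\end{proof}

For an odd cycle of length at least $5$ we can take $N=2$ and $k=3$, which gives dimension at most $9$.

For the right-angled $120$-cell we can take $N=4$ and $k=5$, which gives dimension at most $15$. Indeed, its facets correspond to the elements of the binary icosahedral group, and the five cosets of the binary tetrahedral group form a proper coloring.

\begin{proof}[Proof of Theorem \ref{t.C}]
A vertex adjacent to all the others splits off a finite direct factor, so we may discard such vertices. If none remain, the group is finite.

Order the vertices as in the definition of $k$-degenerate, and choose distinct real numbers $x_s$. Let $P_s(x)$ be the product of the factors $(x-x_u)^2$ over the earlier neighbors $u$ of $s$. Put $y_s^\pm=(x_s,\pm1)\in\R^2$, and consider the symmetric matrix with entries
\[P_s(x_t)\,P_t(x_s)\,\big|y_s^\epsilon-y_t^{\epsilon'}\big|^2.\]
After a positive diagonal rescaling, it is the Gram matrix of a family satisfying \eqref{e.frame}.

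It is the entrywise product of three matrices, of ranks at most $2k+1$, $2k+1$ and $4$. So $L$ has a null frame of dimension at most $4(2k+1)^2$, and Proposition \ref{p.product} applies.
\end{proof}

\subsection{Representations in $\PSL(4,\C)$}
We use the following bound of Pozzetti--Sambarino--Wienhard \cite{PSW}. If $\rho$ is a $1$-Anosov representation in $\SL(d,\R)$ and $1<s\le2$, then $\Hff(\Lambda^1_\rho)\le s$ as soon as
\begin{equation}\label{e.affinity}
\sum_\gamma\frac{\sigma_2}{\sigma_1}(\rho(\gamma))\left(\frac{\sigma_3}{\sigma_1}(\rho(\gamma))\right)^{s-1}<\infty.
\end{equation}

\begin{prop}\label{p.PSL4}
Let $G$ be a graph product of finite groups over a cycle of even length $p\ge6$, and let $\eps>0$. Then $G^0$ embeds in $\SL(6,\Z)$ as a $1$-Anosov subgroup. It also has a faithful $2$-Anosov representation in $\PSU(2,2)$ whose limit set has Hausdorff dimension less than $1+\eps$.
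\end{prop}

\begin{proof}
Apply Proposition \ref{p.product} to the frame of Lemma \ref{l.even}, with $h_s$ taking values in $\tau_s\Z$. We get a $1$-Anosov representation $\rho$ in $\SO_0(4,2)\cap\SL(6,\Z)$.

For a Euclidean norm adapted to the form, $\sigma_3=1$ on $\SO_0(4,2)$. If $q=\max_s|F_s|$, then at most $(pq)^n$ elements have length $n$. Hence the series \eqref{e.affinity} is at most a constant times
\[\sum_n(pq)^n\kappa^{-n(s-1)/p}.\]
For any given $s>1$, this converges once $E_1$, and so $\kappa$, is large enough.

The action on $\wedge^2\C^4$ identifies $\PSU(2,2)$ with ${\rm PSO}_0(4,2)$. Under this identification, the ratio $\sigma_2/\sigma_3$ on $\C^4$ equals the ratio $\sigma_1/\sigma_2$ on $\wedge^2\C^4$. The two limit sets correspond under the Pl\"ucker embedding, which is smooth.
\end{proof}

\subsection{The associated buildings}\label{s.building}
We recall some standard facts for the last two sections; see \cite{Bourdon,Davis,GP}. Let $P\subset\HH^N$ be a compact right-angled polytope with reflection group $W$. Let $G$ be the graph product, over its facet graph, of copies of a group $F$ of order $q\ge2$.

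Glue copies $\{g\}\times P$, for $g\in G$, along their facets of type $s$ according to the cosets of $F_s$. The result is a ${\rm CAT}(-1)$ building $\Delta$ on which $G$ acts properly and cocompactly.

Any two chambers lie in an \emph{apartment}, an isometrically embedded copy of the tiling of $\HH^N$ by $W$. On an apartment, the word metric of $G$ agrees with that of $W$. So the Cayley graph of $G$ is quasi-isometric to $\Delta$ with constants that depend only on $P$. In particular, its hyperbolicity constant does not depend on $q$.

\section{Polygons of finite groups}

Let $P$ be a $p$-gon with $p\ge5$, whose sides are numbered cyclically by $\Z/p$.

\begin{dfn}[$P$-complex]
A \emph{$P$-complex} is a simply connected, locally finite cell complex $X$ with a cellular map $X\to P$ such that:
\begin{itemize}
\item each closed cell is mapped homeomorphically onto a face of $P$;
\item the links of the vertices are graphs without multiple edges.
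\end{itemize}
\end{dfn}

The links are bipartite, so they have girth at least $4$. Hence $X$ is ${\rm CAT}(-1)$ when $P$ is a regular right-angled hyperbolic polygon.

The fundamental group of an acute $p$-gon of finite groups acts properly and cocompactly on a $P$-complex, namely its universal development \cite[II.12]{BH}. The same holds for the type-preserving subgroup of a uniform lattice in a Fuchsian building with $p$-gonal chambers.

Theorem \ref{t.A} follows from the next result, together with Proposition \ref{p.PSL4} for even $p$, and with Lemma \ref{l.polytope} and Proposition \ref{p.product} for odd $p$.

\begin{thm}\label{t.polygon}
Let $\G$ act properly and cocompactly on a $P$-complex $X$, preserving the map to $P$. Then there are a graph product $G$ of finite groups over the $p$-cycle and a finite index subgroup of $\G$ with an injective homomorphism to $G^0$ that is a quasi-isometric embedding.
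\end{thm}

\subsection{Labeling the hyperplanes}
Let $Y$ be the cubical subdivision of $X$. Its vertices are the centers of the cells of $X$. The \emph{type} of such a vertex is the set of sides of $P$ that contain its image. It is $\emptyset$, $\{s\}$ or $\{s,s+1\}$.

Each edge of $Y$ joins a vertex of some type $T$ to one of type $T\sqcup\{s\}$. We call $s$ its \emph{color}, and we call this direction \emph{up}. Opposite edges of a square have the same color and the same upward direction. Consecutive edges of a square have consecutive colors.

All links of $Y$ have girth at least $4$, so $Y$ is a ${\rm CAT}(0)$ square complex. In particular, a geodesic edge path crosses each hyperplane at most once.

By \S\ref{s.building} and the local-to-global principle for quasi-geodesics \cite[Chapter 3]{CDP}, there is a number $R=R(p)$ with the following property, for every choice of $F$:
\begin{enumerate}
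\item[$(*)$] Consider the edge paths in the Cayley graph of $G$ in which every subpath of length $n\le R$ has endpoints at distance at least $n/2$. These paths are uniform quasi-geodesics.
\end{enumerate}

The group $\G$ is hyperbolic and cubulated. By Agol's theorem \cite{Agol}, which builds on \cite{HW}, it is virtually torsion-free and its quasi-convex subgroups are separable. (For polygons of finite groups, separability results go back to Wise \cite{Wise}.) This applies to the stabilizer of a hyperplane $\mathfrak h$.

The elements that move $\mathfrak h$ to a different hyperplane at distance at most $R$ form finitely many double cosets of this stabilizer. There are also finitely many orbits of hyperplanes. Separability therefore gives a torsion-free normal subgroup $\G_0<\G$ of finite index such that distinct hyperplanes at distance at most $R$ lie in different $\G_0$-orbits.

Choose a finite group $F$ and a $\G_0$-invariant labeling $\ell$ of the hyperplanes by elements of $F\setminus\{1\}$, with different labels on different orbits. Let $G$ be the graph product of copies $F_s$ of $F$ over the $p$-cycle.

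To an upward edge of color $s$ dual to $\mathfrak h$, assign $\ell(\mathfrak h)\in F_s$. To the reversed edge, assign its inverse. The product around a square is a commutator of elements of $F_s$ and $F_{s+1}$, so it is trivial.

Since $Y$ is simply connected, multiplying along paths from a base vertex $y_0$ defines a map $f:Y^{(0)}\to G$. It is equivariant for the homomorphism $\phi:\G_0\to G$ given by $\phi(\gamma)=f(\gamma y_0)$.

\subsection{Proof of Theorem \ref{t.polygon}}
Let $e_1\cdots e_n$ be a geodesic edge path in $Y$ with $n\le R$, and let $x_1\cdots x_n$ be the corresponding word. We claim that it represents an element of length at least $n/2$.

Call $i<j$ \emph{linked} if $e_i$ and $e_j$ have the same color $s$ and all edges between them have color $s\pm1$. In that case exactly one of $e_i$, $e_j$ goes up.

Suppose first that $e_i$ goes down. Then all vertices between $e_i$ and $e_j$ have type $\emptyset$, $\{s-1\}$ or $\{s+1\}$. Each of these vertices lies on exactly one edge of color $s$, and for consecutive vertices these edges are opposite sides of a square. So $e_i$ and $e_j$ are dual to the same hyperplane, which is impossible on a geodesic.

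Hence $e_i$ goes up and $e_j$ goes down. In particular, different linked pairs are disjoint. The hyperplanes $\mathfrak h_i,\mathfrak h_j$ dual to these edges are distinct and at distance at most $R$. Therefore
\[x_ix_j=\ell(\mathfrak h_i)\ell(\mathfrak h_j)^{-1}\ne1.\]
For each linked pair, replace $x_i$ by $x_ix_j$ and delete $x_j$. This uses only the commutation relations. It leaves a word of length at least $n/2$ in nontrivial letters.

To see that the new word is reduced, take two consecutive letters of type $t$ in it, at the original positions $i<k$. Let $i'$ be the partner of $i$ if there is one, and $i'=i$ otherwise. The pair $i',k$ is not linked. So some position $l\in(i',k)$ carries a letter of type $s\nsim t$. If that letter was deleted, its partner also lies in $(i',k)$, since no letter of type $t$ separates a linked pair of type $s$. In either case a letter of type $s$ remains between $i$ and $k$. This proves the claim.

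By $(*)$, the map $f$ sends geodesics to uniform quasi-geodesics. Thus $\phi$ is a quasi-isometric embedding. Its kernel is finite, and hence trivial. The finite index subgroup $\phi^{-1}(G^0)$ is as required.\qed

\section{Quasi-isometric embeddings}

We now prove Theorem \ref{t.B}. It follows from the next proposition. For part (1), take a right-angled hexagon and apply Proposition \ref{p.PSL4}. For part (2), take the $120$-cell and apply Lemma \ref{l.polytope} and Proposition \ref{p.product}.

\begin{prop}\label{p.universal}
Let $P\subset\HH^{n+1}$ be a compact right-angled polytope, with $n\ge1$, and let $H$ be a hyperbolic group with $\dim\partial H\le n$. If $q$ is large enough, then $H$ embeds quasi-isometrically in the building $\Delta$ of \S\ref{s.building}.
\end{prop}

We may assume that $H$ is infinite.

\subsection{A light map to the sphere}
The \emph{$r$-components} of a subset of a metric space are the classes of points that can be joined inside the subset by chains with steps of length at most $r$. A map $f$ is \emph{Lipschitz light} if there is $A\ge1$ such that:
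\begin{itemize}
\item $f$ is $A$-Lipschitz;
\item if $U$ has diameter at most $r$, then the $r$-components of $f^{-1}(U)$ have diameter at most $Ar$.
\end{itemize}
We use two known results.

\begin{thm}[Buyalo--Lebedeva \cite{BL}]
The boundary of a hyperbolic group, with a visual metric, has Nagata dimension equal to its topological dimension.
\end{thm}

\begin{thm}[David \cite{David}]
If a metric space $(Z,d)$ has Nagata dimension $n$ and $0<\alpha<1$, then $(Z,d^\alpha)$ has a Lipschitz light map to $\R^n$.
\end{thm}

A snowflake of a visual metric is visual, and a bounded subset of $\R^n$ embeds in the round sphere in a bi-Lipschitz way. So there are a visual metric $d$ of diameter at most $1$ on $Z=\partial H$ and a Lipschitz light map
\[f:(Z,d)\to\mathbb S^n=\partial\HH^{n+1}.\]
Let $A$ be its constant. The space $(Z,d)$ is doubling.

\subsection{Labels on walls}
Fix a point $o$ in the interior of $P$, and measure distances on $\mathbb S^n$ from $o$. Each wall $\mathfrak w$ of the reflection group $W$ bounds an open half-space not containing $o$. Let $U_{\mathfrak w}\subset\mathbb S^n$ be the corresponding open cap. Its diameter satisfies $r_{\mathfrak w}\asymp e^{-d(o,\mathfrak w)}$.

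Since $P$ is compact, every geodesic crosses some wall transversally. By cocompactness, every segment of a certain fixed length crosses a wall at an angle bounded away from zero. It follows that there is $c\in(0,1)$ with the following property:
\begin{equation}\label{e.caps}
\begin{gathered}
\text{for all }\xi\in\mathbb S^n\text{ and }0<r\le1\text{, some wall }\mathfrak w\text{ satisfies}\\
cr\le r_{\mathfrak w}\le r\quad\text{and}\quad B(\xi,2cr)\subset U_{\mathfrak w}.
\end{gathered}
\end{equation}

Replacing each letter of a reduced word by its type defines a map $G\to W$. It induces a $1$-Lipschitz map $\pi:\Delta\to\HH^{n+1}$. The letters of a reduced word for $w\in W$ correspond to the walls that separate $P$ from $wP$. By the normal form theorem, an element of $G$ lying over $w$ is the same as a labeling of these walls by elements of $F\setminus\{1\}$. This has two consequences.
\begin{enumerate}[(a)]
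\item A labeling $\ell$ of all walls defines a section $\iota_\ell:\HH^{n+1}\to\Delta$ of $\pi$ through the base chamber. It is an isometric embedding, since both $\iota_\ell$ and $\pi$ are $1$-Lipschitz.
\item The label at $\mathfrak w$ is locally constant on the preimage under $\pi$ of the open half-space beyond $\mathfrak w$. Indeed, two chambers sharing a facet have the same labels, except at the wall that contains the image of this facet.
\end{enumerate}

For each wall $\mathfrak w$, consider the $r_{\mathfrak w}$-components of $f^{-1}(U_{\mathfrak w})$. They have diameter at most $Ar_{\mathfrak w}$ and are $r_{\mathfrak w}$-separated. By doubling, each of them lies within distance $(2A/c)r_{\mathfrak w}$ of a bounded number of others, and the bound does not depend on $\mathfrak w$.

So, for large $q$, we can color these components by elements of $F\setminus\{1\}$ in such a way that distinct components within distance $(2A/c)r_{\mathfrak w}$ have different colors.

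For $x\in Z$, let $\ell_x(\mathfrak w)$ be the color of the component of $x$ if $f(x)\in U_{\mathfrak w}$, and an arbitrary label otherwise. Let $\alpha_x$ be the ray from $o$ to $f(x)$, and put $\beta_x=\iota_{\ell_x}\circ\alpha_x$. This is a geodesic ray in $\Delta$. We denote its endpoint by $\Phi(x)\in\partial\Delta$.

\subsection{Proof of Proposition \ref{p.universal}}
Let $x\ne y$ and $\delta=d(x,y)$. We show that the Gromov product at $o$ satisfies
\begin{equation}\label{e.Gromov}
(\Phi(x)\,|\,\Phi(y))=-\log\delta+O(1).
\end{equation}

\medskip\noindent\emph{Lower bound.}
Let $t=-\log\delta-t_0$, where $t_0$ is a large constant. We may assume $t>0$. Since $f$ is Lipschitz, $\alpha_x(t)$ and $\alpha_y(t)$ are at distance at most $1$.

Consider a wall $\mathfrak w$ crossed by both rays before time $t$. Then $f(x),f(y)\in U_{\mathfrak w}$ and $r_{\mathfrak w}\ge\delta$. So $x$ and $y$ lie in the same component, and $\ell_x(\mathfrak w)=\ell_y(\mathfrak w)$.

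Hence one labeling agrees with $\ell_x$ on the walls crossed by $\alpha_x$ before time $t$, and with $\ell_y$ on the walls crossed by $\alpha_y$ before time $t$. By (a), the points $\beta_x(t)$ and $\beta_y(t)$ are at distance at most $1$. The Gromov product is therefore at least $t-O(1)$.

\medskip\noindent\emph{Upper bound.}
Let $r=\delta/(2A)$. Suppose first that $f(x)$ and $f(y)$ are at distance at least $cr$. Since $\pi$ is $1$-Lipschitz and sends $\beta_x,\beta_y$ to $\alpha_x,\alpha_y$, we have
\[(\Phi(x)\,|\,\Phi(y))\le(f(x)\,|\,f(y))\le-\log\delta+O(1).\]

Otherwise, apply \eqref{e.caps} with $\xi=f(x)$. Both $f(x)$ and $f(y)$ lie in $U_{\mathfrak w}$, at distance at least $cr$ from its boundary. The components for $\mathfrak w$ have diameter at most $Ar<\delta$, so $x$ and $y$ lie in different components. Since $\delta\le(2A/c)r_{\mathfrak w}$, we get $\ell_x(\mathfrak w)\ne\ell_y(\mathfrak w)$.

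Let $t$ be large. By (b), every path from $\beta_x(t)$ to $\beta_y(t)$ projects to a path that meets $\mathfrak w$. Both $\alpha_x(t)$ and $\alpha_y(t)$ are at distance at least $t+\log\delta-O(1)$ from $\mathfrak w$. Therefore
\[d_\Delta(\beta_x(t),\beta_y(t))\ge2t+2\log\delta-O(1).\]
This completes the proof of \eqref{e.Gromov}.

\medskip
By \eqref{e.Gromov}, the map $\Phi$ is a bi-Lipschitz embedding for visual metrics. An infinite hyperbolic group is a visual hyperbolic space, and $\Delta$ is geodesic and hyperbolic. By the extension theorem of Bonk--Schramm \cite{BoS} (see also \cite[Chapter 7]{BuS}), the map $\Phi$ is induced by a quasi-isometric embedding $H\to\Delta$.\qed

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem{BBP} S. Bader, O. Bensaid and H. Petyt, \emph{Quasiisometric embeddings between right-angled Artin groups: flexibility}, arXiv:2605.13314.

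\bibitem{Birkhoff} G. Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. 85 (1957).

\bibitem{BPS} J. Bochi, R. Potrie and A. Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019).

\bibitem{BoS} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).

\bibitem{Bourdon} M. Bourdon, \emph{Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow}, Geom. Funct. Anal. 7 (1997).

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{BDS} S. Buyalo, A. Dranishnikov and V. Schroeder, \emph{Embedding of hyperbolic groups into products of binary trees}, Invent. Math. 169 (2007).

\bibitem{BL} S. Buyalo and N. Lebedeva, \emph{Dimensions of locally and asymptotically self-similar spaces}, St. Petersburg Math. J. 19 (2008).

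\bibitem{BuS} S. Buyalo and V. Schroeder, \emph{Elements of asymptotic geometry}, European Mathematical Society, 2007.

\bibitem{CT} R. Canary and K. Tsouvalas, \emph{Topological restrictions on Anosov representations}, J. Topol. 13 (2020).

\bibitem{CK} J. Cheeger and B. Kleiner, \emph{Realization of metric spaces as inverse limits, and bilipschitz embedding in $L_1$}, Geom. Funct. Anal. 23 (2013).

\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{DGK} J. Danciger, F. Gu\'eritaud and F. Kassel, \emph{Convex cocompactness in pseudo-Riemannian hyperbolic spaces}, Geom. Dedicata 192 (2018).

\bibitem{David} G. C. David, \emph{A non-injective Assouad-type theorem with sharp dimension}, arXiv:2301.06467.

\bibitem{Davis} M. Davis, \emph{Buildings are ${\rm CAT}(0)$}, in Geometry and cohomology in group theory, London Math. Soc. Lecture Note Ser. 252, 1998.

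\bibitem{DFWZ} S. Douba, B. Fl\'echelles, T. Weisman and F. Zhu, \emph{Cubulated hyperbolic groups admit Anosov representations}, arXiv:2309.03695.

\bibitem{FPV} J. Farre, B. Pozzetti and G. Viaggi, \emph{Topological and geometric restrictions on hyperconvex representations}, arXiv preprint, 2024.

\bibitem{GP} D. Gaboriau and F. Paulin, \emph{Sur les immeubles hyperboliques}, Geom. Dedicata 88 (2001).

\bibitem{Green} E. Green, \emph{Graph products of groups}, Ph.D. thesis, University of Leeds, 1990.

\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

\bibitem{HW} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem{Kapovich} M. Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. 9 (2005).

\bibitem{KLP} M. Kapovich, B. Leeb and J. Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and euclidean buildings}, Geom. Topol. 22 (2018).

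\bibitem{KL} G. Kozma and A. Lubotzky, \emph{Linear representations of random groups}, Bull. Math. Sci. 9 (2019).

\bibitem{Labourie} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem{Pansu} P. Pansu, \emph{Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. Ser. A I Math. 14 (1989).

\bibitem{PSW} B. Pozzetti, A. Sambarino and A. Wienhard, \emph{Anosov representations with Lipschitz limit set}, Geom. Topol. 27 (2023).

\bibitem{Wang} S. Wang, \emph{Representations of surface groups and right-angled Artin groups in higher rank}, Algebr. Geom. Topol. 7 (2007).

\bibitem{Wise} D. Wise, \emph{The residual finiteness of negatively curved polygons of finite groups}, Invent. Math. 149 (2002).

\end{thebibliography}

\end{document}
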